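\documentclass[leqno,10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalheight=22 true cm, totalwidth=14 true cm]{geometry}
\usepackage{hyperref}

\newtheorem{thmintro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\bK{{\mathbf K}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\la{\lambda}
\def\La{\Lambda}
\def\sg{\sigma}
\def\ep{\varepsilon}
\def\what{\widehat}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
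\DeclareMathOperator{\diag}{diag}

\title{Analytic classification of $q$-difference equations with $|q|=1$,\\
without diophantine conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Let $q$ be a complex number of modulus one which is not a root of unity. For $q$-difference modules over the field $\bK=\C(\{x\})$ of meromorphic germs, L.~Di Vizio obtained the following result.

\begin{thmintro}[{\cite[\S3.2]{DV}}]\label{intro:DV}
Assume that $\sum_n x^n/\big((1-q)\cdots(1-q^n)\big)$ converges. A $q$-difference module over $\bK$ is determined up to isomorphism by its formal completion if and only if it is almost admissible.
\end{thmintro}

Almost admissibility is a diophantine condition on the ratios of the exponents of each slope. When it holds, the analytic classification coincides with the formal one, which Y.~Soibelman and V.~Vologodsky describe in \cite{SV}.

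The theorem leaves two questions open: what happens for the other values of $q$, and how to classify the modules that are not almost admissible. For $|q|\neq1$, the analytic classes within a formal class are described by J.-P.~Ramis, J.~Sauloy and C.~Zhang \cite{RSZ}. For $|q|=1$, the later work known to us deals with the convergence of solutions, under arithmetic hypotheses \cite{GGL} or for special equations \cite[\S2]{GRW}. Here we answer both questions. We classify all $q$-difference modules over $\bK$, with no hypothesis on the exponents and no further hypothesis on $q$.

$$\ast\ast\ast$$

Let $\cB_q$ be the category of $q$-difference modules over $\bK$, and $\cB_q^f$ the subcategory of fuchsian modules, that is, pure modules of slope zero. The first step, proved in \cite{DV} for almost admissible modules, holds in general.

\begin{thmintro}\label{intro:graded}
The category $\cB_q$ is equivalent to the category of $\Q$-graded objects of $\cB_q^f$, compatibly with formal completion.
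\end{thmintro}

A fuchsian module is given by a convergent matrix $A=A_0+O(x)$, acting on a space $V$, where the set $\La$ of eigenvalues of $A_0$ injects into $\C^*/q^\Z$. Let $V_\la$ be the generalized eigenspaces of $A_0$. There is a unique formal matrix $F=I+O(x)$ with $A(x)F(qx)=F(x)A_0$.

In \S\ref{sec:div} we attach to $q$ and $\La$ integers $1=N_0<N_1<\cdots$ and thresholds $\rho_k$ comparable to $e^{-cN_k}$, where $c$ is any large constant. A monomial $Ex^n$ with $E\in\Hom(V_\la,V_\mu)$ is \emph{$k$-resonant} if $n<N_{k+1}$ and $|q^n\mu/\la-1|<\rho_k$. Let $[F]_k$ be the sum of the $k$-resonant monomials of $F$. A sequence $(X_k)$, with $X_k$ defined modulo $x^{N_{k+1}}$, is \emph{moderate} if there is a constant $C$ such that the coefficient of $x^n$ in $X_k$ is always bounded by $e^{C(n+N_k)}$. Our main result says that the resonant coefficients of $F$ are a complete set of invariants, and determines their range.

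\begin{thmintro}\label{intro:main}
\begin{enumerate}
\item Two matrices $A,A'$ with constant term $A_0$ define isomorphic modules over $\bK$ if and only if the sequence $\big([F']_k\,f\,[F]_k^{-1}\big)_k$ is moderate for some $f\in GL(V)$ commuting with $A_0$.
\item An explicit recursion attaches a sequence $(S_k(b))_k$ to every convergent series $b=O(x)$ whose monomials of degree in $[N_k,N_{k+1})$ are $k$-resonant for each $k$. Every sequence $([F]_k)_k$ is of this form. Conversely, every $(S_k(b))_k$ comes from a convergent matrix $A$, up to a moderate left factor with moderate inverse.
\end{enumerate}
\end{thmintro}

Theorem \ref{thm:main} states this as an equivalence of categories. For the values of $q$ allowed in Theorem \ref{intro:DV}, each $[F]_k$ lies in a unipotent group of dimension at most $r(r-1)/2$, where $r=\dim V$. It can be thought of as a Stokes matrix attached to a scale.

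To state the consequences, draw an \emph{arrow} $\la\to\mu$ when
$$\liminf_{n\to+\infty}|q^n\mu/\la-1|^{1/n}=0 .$$
We call $q$ \emph{super-Liouville} if $1\to1$. These are exactly the values of $q$ that Theorem \ref{intro:DV} excludes.

\begin{thmintro}\label{intro:cons}
\begin{enumerate}
\item A module is determined by its formal completion if and only if no arrow joins two exponents, equal or not, of the same slope. Otherwise its formal class contains continuum many analytic classes.
\end{enumerate}
Consider now a fuchsian formal class with set of exponents $\La$.
\begin{enumerate}\setcounter{enumi}{1}
\item The formal summand attached to a subset $\La'\subset\La$ converges for all modules in the class if and only if no arrow leaves $\La'$.
\item In rank at least $2$, the class contains a simple module if and only if every element of $\La$ is joined to every element of $\La$ by a directed path of positive length.
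\item If there is an arrow, analytic isomorphism in the class is not Borel reducible to the orbit relation of any Borel action of a Polish group.
\end{enumerate}
\end{thmintro}

The parameter $b$ of a module is not unique. By the last assertion, no Borel normal form can be. We treat only complex coefficients, whereas much of \cite{DV} also applies to ultrametric fields.

The proof rests on the fact that $[F]_kF^{-1}$ is given by a Riesz projector of a \emph{linear} operator built from $A$. Each scale is thus estimated directly from $A$, and the losses that lead to Brjuno conditions do not accumulate. The other ingredients have precedents. Estimating $\prod|z-q^n|$ by continued fractions is classical, cf.\ \cite{DLPS}. Keeping resonant terms, scale by scale, to handle Liouville frequencies is the strategy of \cite{AFK,HY} for $SL_2(\mathbb R)$-cocycles on the circle. Grouping exponents whose differences are Liouville appears in the $p$-adic theory \cite[\S3.4]{Ked}. Theorem \ref{intro:graded} adapts the slope filtration of \cite{Sau} and uses the well-known $SL_2(\Z)$ symmetry of the quantum torus; its formal version is in \cite{SV}.

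\section{Small divisors at every scale}\label{sec:div}

We fix:
\begin{itemize}
\item a finite non-empty set $\La\subset\C^*$, with $s$ elements, pairwise distinct modulo $q^\Z$;
\item the constants $\kappa=36s^4$, $J=(\kappa+1)s^2+2$ and $\Gamma=10^J$;
\item a real number $c$ such that $200\,\Gamma\kappa^2N<e^{cN/2}$ for all integers $N\geq1$.
\end{itemize}
Every sufficiently large $c$ is allowed.

\subsection{The scales}

Write $q^{\pm1}=e^{2i\pi\omega}$ with $0<\omega<1/2$, and let $d_l$ be the denominators of the convergents of $\omega$. Recall from \cite{Kh} that $\|n\omega\|\geq\|d_l\omega\|>1/(2d_{l+1})$ for $0<n<d_{l+1}$, where $\|\cdot\|$ is the distance to $\Z$. An integer $d$ minimizing $|q^n-1|$ on an interval $1\le n\le D$ is one of the $d_l$. Since $|q^n-1|=2\sin\pi\|n\omega\|\geq4\|n\omega\|$, such a $d$ satisfies
\begin{equation}\label{eq:cf}
|q^n-1|\geq \frac2d\quad(0<n<d),\qquad
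|q^n-1|\geq|q^d-1|\quad\Big(0<n\le\frac{2}{|q^d-1|}\Big).
\end{equation}

\begin{defn}
Set $N_0=1$ and, for $k\geq0$,
$$\delta_k=e^{-cN_k},\qquad \ep_k=\min_{1\le n\le\kappa N_k}|q^n-1|,\qquad
N_{k+1}=\max\big(\kappa N_k,\lfloor\delta_k/\ep_k\rfloor\big).$$
\end{defn}

Thus the scales grow geometrically, except that a long range of degrees in which $q$ imitates a root of unity counts as a single step.

\begin{lemma}\label{lem:scales}
\begin{enumerate}
\item For $0<n\le N_{k+1}$ we have $|q^n-1|\geq\ep_k\geq\delta_k/(2N_{k+1})>100\,\Gamma\delta_{k+1}$.
\item For $k\geq1$ and $0<n\le N_k$ we have $|q^n-1|\geq e^{-cn}/(2N_k)$.
\item For $0\le n\le N_{k+1}$ there is an integer $n_0\in[0,\kappa N_k]$, positive if $n$ is, with $|q^n-q^{n_0}|\le\delta_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. The first inequality is clear if $N_{k+1}=\kappa N_k$. Otherwise $N_{k+1}\le2/\ep_k$ and \eqref{eq:cf} applies. The second holds because $\delta_k/\ep_k<N_{k+1}+1$. The third follows from $\delta_k\geq e^{-cN_{k+1}/2}$ and the choice of $c$.

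2. Apply 1 to an index $j<k$ with $N_j\le n\le N_{j+1}$.

3. Take $n_0=n$ if $n\le\kappa N_k$. Otherwise let $d\le\kappa N_k$ realize $\ep_k$ and take $n_0\in[1,d]$ congruent to $n$ modulo $d$. Then $|q^n-q^{n_0}|\le N_{k+1}\ep_k\le\delta_k$.
\end{proof}

\begin{prop}\label{prop:product}
If $z\in\C$ and $\mathcal I$ is a set of $N_k$ consecutive integers, then
$$\prod_{n\in \mathcal I}\min(1,|z-q^n|)\geq e^{-(c+11)N_k}\min_{n\in \mathcal I}\min(1,|z-q^n|).$$
\end{prop}

\begin{proof}
Take first $m$ points of the unit circle at mutual distances at least $\eta$, ordered by their distance to $z$. If $j+1$ of them are within $\varrho$ of $z$, they lie on an arc of length at most $2\pi\varrho$. So the $(j+1)$-th point is at distance at least $j\eta/2\pi$ from $z$, and this number is at most $1$. The product of $\min(1,|z-\cdot|)$ over all the points but the nearest is therefore at least
\begin{equation}\label{eq:sep}
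(m-1)!\,(\eta/2\pi)^{m-1}\geq\big(m\eta/2\pi e\big)^{m-1}.
\end{equation}

The case $k=0$ is trivial. Let $N=N_k$ with $k\geq1$, and let $d$ minimize $|q^n-1|$ on $[1,N]$. Cut $\mathcal I$ into $m=\lceil N/d\rceil$ intervals with at most $d$ elements each. In an interval with $m'$ elements, the points $q^n$ are $2/d$-separated by \eqref{eq:cf}. By \eqref{eq:sep}, all but the nearest contribute at least $(m'/\pi ed)^{m'}\geq e^{-\pi d}$. Over the $m$ intervals this gives at least $e^{-2\pi N}$.

The $m$ remaining points are $\eta$-separated with $\eta=|q^d-1|\geq e^{-cd}/2N$. By \eqref{eq:sep}, all but the nearest contribute at least $(e^{-cd}/4\pi ed)^{m-1}\geq e^{-(c+4)N}$.
\end{proof}

\subsection{Resonances}

A \emph{type} is a triple $(\la,\mu,n)\in\La^2\times\Z_{\geq0}$. Its \emph{degree} is $n$ and its \emph{divisor} is $|q^n\mu/\la-1|$. A \emph{chain} of length $j$ is a sequence of types $(\la_{i-1},\la_i,n_i)$, $1\le i\le j$, with all $n_i>0$. Its degree is $\sum n_i$.

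\begin{lemma}\label{lem:gap}
For each $k$ there is $\rho_k\in[100\delta_k,\Gamma\delta_k]$ such that no type of degree less than $N_{k+1}$ has its divisor in $[\rho_k/3,3\rho_k]$.
\end{lemma}

\begin{proof}
Put $\delta=\delta_k$. The $(\kappa+1)s^2+1$ intervals $[10^j\delta/3,\,3\cdot10^j\delta]$, $2\le j\le J$, are at mutual distances greater than $4\delta$. Fix $\theta=\mu/\la$ and suppose that $|q^n\theta-1|$ lies in one of them, with $n<N_{k+1}$. Then $1/2\le|\theta|\le2$. For $n_0$ as in Lemma \ref{lem:scales}(3), the number $|q^{n_0}\theta-1|$ is within $2\delta$ of that interval, and in particular at most $4\Gamma\delta$.

Two distinct such integers $n_0,n_0'$ satisfy $|q^{n_0-n_0'}-1|\le16\Gamma\delta$. Hence $|n_0-n_0'|\geq N_k$, by Lemma \ref{lem:scales}(1) if $k\geq1$ and trivially if $k=0$. So there are at most $\kappa+1$ of them, and each $\theta$ rules out at most $\kappa+1$ intervals. One interval remains.
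\end{proof}

\begin{defn}
Fix such numbers $\rho_k$. A type is \emph{$k$-resonant} if its degree is less than $N_{k+1}$ and its divisor is less than $\rho_k$. The index $k$ is \emph{periodic} if $\ep_k<\rho_k$.
\end{defn}

\begin{prop}\label{prop:res}
\begin{enumerate}
\item If $(\la,\mu,n)$ and $(\mu,\nu,m)$ are $k$-resonant and $n+m<N_{k+1}$, then $(\la,\nu,n+m)$ is $k$-resonant.
\item A $(k+1)$-resonant type of degree less than $N_{k+1}$ is $k$-resonant.
\item A chain of $k$-resonant types, of length $j$ and degree $n<N_{k+1}$, satisfies $\lfloor j/s\rfloor N_k\le n$. If $k$ is not periodic, then $j<s$.
\item Two consecutive indices are never both periodic.
\end{enumerate}
\end{prop}

\begin{proof}
1. The two divisors are less than $\rho_k/3$ by Lemma \ref{lem:gap}. So the third is less than $2\rho_k/3+\rho_k^2/9<\rho_k$.

2. We have $\rho_{k+1}\le\Gamma\delta_{k+1}<\delta_k<\rho_k$.

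3. Any $s$ consecutive types of the chain contain a subchain going from some $\la$ to itself. By 1, its degree $m$ satisfies $|q^m-1|<\rho_k$. Lemma \ref{lem:scales}(1) then gives $m\geq N_k$ and $\ep_k<\rho_k$.

4. If $\ep_k<\rho_k$, then $\kappa N_{k+1}\ep_k\le\max(\kappa^2N_k\rho_k,\kappa\delta_k)<1$. By \eqref{eq:cf}, $\ep_{k+1}=\ep_k$. This exceeds $\rho_{k+1}$ by Lemma \ref{lem:scales}(1).
\end{proof}

\section{Factorization of formal solutions}\label{sec:fact}

Let $\cO=\C\{x\}$ and $\sg f(x)=f(qx)$. Fix a finite dimensional space $V$ and $A_0\in GL(V)$ with spectrum contained in $\La$. Choose a hermitian norm for which the generalized eigenspaces $V_\la$ are orthogonal.

A \emph{monomial of type $(\la,\mu,n)$} is an expression $Ex^n$, where $E$ lies in the block $\Hom(V_\la,V_\mu)$ of $\End(V)$. We write $X=\sum X_{(n)}x^n$. If $X$ is a polynomial, or a class modulo $x^N$ represented in degree less than $N$, we put $\|X\|=\sum|X_{(n)}|$. The letter $C$ denotes constants that do not depend on $k$ or $n$ and may change from line to line.

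A \emph{system} is a convergent matrix $A=A_0+O(x)$. Its \emph{normalized solution} is the formal matrix $F=I+O(x)$ such that $A\sg(F)=FA_0$, that is,
\begin{equation}\label{eq:rec}
F_{(n)}A_0-q^nA_0F_{(n)}=\sum_{l<n}q^lA_{(n-l)}F_{(l)}\qquad(n\geq1).
\end{equation}
It exists and is unique, because the operator on the left preserves each block and has eigenvalues $\la-q^n\mu\neq0$. The same definition applies modulo $x^N$.

\subsection{The resonant part}

Let $\cA_k\subset\End(V)[x]/(x^{N_{k+1}})$ be the span of the monomials of $k$-resonant type, and let $[X]_k$ be the sum of the $k$-resonant monomials of $X$. By Proposition \ref{prop:res}(1), $\cA_k$ is an algebra. It contains $A_0^{\pm1}$ and is stable under $\sg$. Its elements with constant term $I$ form a group $U_k$. By \eqref{eq:rec}, the normalized solution of a matrix $A_0+O(x)$ in $\cA_k$ lies in $U_k$.

\begin{defn}
A sequence $(X_k)_{k\geq0}$ of matrices, with $X_k$ defined modulo $x^{N_{k+1}}$, is \emph{moderate} if $|(X_k)_{(n)}|\le e^{C(n+N_k)}$ for some $C$ and all $k$ and $n<N_{k+1}$. It is a \emph{moderate unit} if $(X_k^{-1})$ is also moderate.
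\end{defn}

Products of moderate sequences are moderate, and $\sg$ preserves them. A formal series converges if and only if the sequence of its truncations is moderate: for the ``if'' part, bound the coefficient of $x^n$ using the index $k$ with $N_k\le n<N_{k+1}$.

\begin{thm}\label{thm:fact}
If $F$ is the normalized solution of a system, then $([F]_kF^{-1})_k$ is a moderate unit.
\end{thm}

We deduce this from an estimate that will be used again in \S\ref{subsec:param}. For $n\geq1$, let $w_n(A)$ be the maximum, over all chains of degree $n$, of the product of the norms of the monomials of $A$ whose types make up the chain. Put $w_0(A)=1$. There are at most $(2s^2)^n$ chains of degree $n$.

\begin{prop}\label{prop:riesz}
Let $N\le N_{k+1}$. Let $A=A_0+O(x)$ be defined modulo $x^N$, with normalized solution $F$, and put $G=F[F^{-1}]_k$ and $H=[F]_kF^{-1}$ modulo $x^N$. Then
$$|G_{(n)}|,\ |H_{(n)}|\le e^{C(n+N_k)}\,w_n(A)\qquad(n<N),$$
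where $C$ does not depend on $k$, $N$ or $A$.
\end{prop}

\begin{proof}
Consider three linear operators on $\End(V)[x]/(x^N)$:
$$\cT_0X=A_0\sg(X)A_0^{-1},\qquad \cT X=A\sg(X)A_0^{-1},\qquad \cT'X=A_0\sg(X)A^{-1}.$$
The monomials of type $(\la,\mu,n)$ are generalized eigenvectors of $\cT_0$ for the eigenvalue $q^n\mu/\la$. So $X\mapsto[X]_k$ is the spectral projector of $\cT_0$ for the disc $|z-1|<\rho_k$. The equation $A\sg(F)=FA_0$ gives $\cT(FX)=F\,\cT_0(X)$ and $\cT'(XF^{-1})=\cT_0(X)F^{-1}$. Writing $I=FF^{-1}$, we obtain
$$G=\frac1{2i\pi}\oint_{|z-1|=\rho_k}(z-\cT)^{-1}I\,dz,\qquad
H=\frac1{2i\pi}\oint_{|z-1|=\rho_k}(z-\cT')^{-1}I\,dz .$$

Fix $z$ on this circle and let $R_l=(z-q^l\Ad A_0)^{-1}$, acting on $\End(V)$. The matrices $X=(z-\cT)^{-1}I$ and $X'=(z-\cT')^{-1}I$ have constant term $R_0(I)$, and for $n\geq1$
\begin{align*}
X_{(n)}&=R_n\Big(\sum_{l<n}q^lA_{(n-l)}X_{(l)}A_0^{-1}\Big),\\
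X'_{(n)}&=R_n\Big(\Big(A_{(n)}-z\sum_{l<n}X'_{(l)}A_{(n-l)}\Big)A_0^{-1}\Big).
\end{align*}
Expand these recursions and split $A-A_0$ into monomials. The operators $R_l$ and multiplication by $A_0^{-1}$ preserve the blocks, so only products along chains survive. Each $R_l$ occurs at most once in each term. Hence
$$|X_{(n)}|,\ |X'_{(n)}|\le C^{n+1}w_n(A)\prod_{l=0}^n\max(1,|R_l|).$$

By Cramer's rule, $|R_l|\le C\prod_\theta\min(1,|z/\theta-q^l|)^{-1}$, where $\theta$ runs through the eigenvalues of $\Ad A_0$ with multiplicity. By Lemma \ref{lem:gap}, $|z-q^l\theta|\geq2\rho_k/3\geq\delta_k$ for all $l<N_{k+1}$. Cover $[0,n]$ by at most $1+n/N_k$ sets of $N_k$ consecutive integers, all contained in $[0,N_{k+1})$. Proposition \ref{prop:product}, applied to each set and each point $z/\theta$, gives $\prod_{l\le n}\max(1,|R_l|)\le e^{C(n+N_k)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fact}]
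Since $A$ converges, $w_n(A)\le e^{Cn}$. So $G_k=F[F^{-1}]_k$ and $H_k=[F]_kF^{-1}$ are moderate. So is $P_k=H_kG_k=[F]_k[F^{-1}]_k$, which belongs to $U_k$.

The coefficient of $x^n$ in $P_k^{-1}=\sum_j(I-P_k)^j$ is a sum over chains of $k$-resonant types of degree $n$. By Proposition \ref{prop:res}(3), such a chain has length $j\le s(1+n/N_k)$. Its contribution is at most $e^{C(n+jN_k)}\le e^{C(s+1)(n+N_k)}$. Therefore $(P_k^{-1})$ is moderate, and so is $H_k^{-1}=G_kP_k^{-1}$.
\end{proof}

\subsection{Gluing the scales}

\begin{lemma}\label{lem:glue}
Let $S_k\in U_k$ for $k\geq0$. Suppose that $T_k=S_{k+1}S_k^{-1}$, taken modulo $x^{N_{k+1}}$, satisfies $\|T_k^{\pm1}\|\le e^{CN_{k+1}}$. Then there is a formal matrix $F=I+O(x)$ such that $(FS_k^{-1})$ is a moderate unit. If all the $S_k$ have coefficients in a unital subalgebra of $\End(V)$, so does $F$.
\end{lemma}

\begin{proof}
Put $G_0=H_0=I$. Let $G_{k+1}$ and $H_{k+1}$ be the polynomials of degree less than $N_{k+1}$ that are congruent to $G_kT_k^{-1}$ and $T_kH_k$ modulo $x^{N_{k+1}}$. Then $\|G_k\|$ and $\|H_k\|$ are at most $e^{C(N_1+\dots+N_k)}\le e^{2CN_k}$, so both sequences are moderate.

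Modulo $x^{N_{k+1}}$ we have $G_{k+1}S_{k+1}\equiv G_kS_k$ and $G_{k+1}H_{k+1}\equiv G_kH_k$. Hence there are formal matrices $F$ and $P$, with constant term $I$, such that $F\equiv G_kS_k$ and $P\equiv G_kH_k$ modulo $x^{N_{k+1}}$ for all $k$. The truncations of $P$ are moderate, so $P$ and $P^{-1}$ converge. Thus $G_k^{-1}\equiv H_kP^{-1}$ is moderate. The last assertion is clear from the construction.
\end{proof}

\subsection{Free parameters}\label{subsec:param}

Let $\cR(V)$ be the vector space of convergent matrices $b=O(x)$ whose monomials of degree in $[N_k,N_{k+1})$ are $k$-resonant, for every $k$.

\begin{defn}\label{def:S}
For $b\in\cR(V)$, define $B_k\in\cA_k$ and $S_k=S_k(b)\in U_k$ by induction on $k$.
\begin{itemize}
\item Let $\tilde S=[S_{k-1}]_k$ modulo $x^{N_k}$, with $\tilde S=I$ if $k=0$.
\item Let $B_k$ agree with $\tilde SA_0\sg(\tilde S)^{-1}$ in degrees less than $N_k$, and with $b$ in degrees $N_k\le n<N_{k+1}$.
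\item Let $S_k$ be the normalized solution of $B_k$ modulo $x^{N_{k+1}}$.
\end{itemize}
\end{defn}

By uniqueness, $S_k\equiv[S_{k-1}]_k$ modulo $x^{N_k}$. In words, each step discards the monomials that are no longer resonant and feeds in new ones from $b$.

\begin{thm}\label{thm:param}
\begin{enumerate}
\item For every system $A$, with normalized solution $F$, there is a unique $b(A)\in\cR(V)$ such that $S_k(b(A))=[F]_k$ for all $k$.
\item For every $b\in\cR(V)$ there is a system $A_b$ whose normalized solution $F$ makes $(FS_k(b)^{-1})$ a moderate unit. If $b$ has coefficients in a subalgebra containing all the $\End(V_\la)$, so do $A_b$ and $F$.
\end{enumerate}
\end{thm}

\begin{proof}
1. Put $H_k=[F]_kF^{-1}$ and $B_k=[F]_kA_0\sg([F]_k)^{-1}\in\cA_k$. We must take $b_{(n)}=(B_k)_{(n)}$ for $N_k\le n<N_{k+1}$. Since $B_k=H_kA\sg(H_k)^{-1}$ is moderate by Theorem \ref{thm:fact}, the series $b$ converges. By Proposition \ref{prop:res}(2), $[[F]_{k-1}]_k\equiv[F]_k$ modulo $x^{N_k}$. So $S_k(b)=[F]_k$ by induction.

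2. Let $t_k$ be the least $t\geq0$ such that $|(B_k)_{(n)}|\le e^{tN_k}$ for $0<n<N_k$. We show that $(t_k)$ is bounded.

Put $\gamma_k=2s$ if $k$ is periodic and $\gamma_k=s/\kappa$ otherwise. By Proposition \ref{prop:res}(3), the length $j$ of a chain of $k$-resonant types of degree less than $N_{k+1}$ satisfies $jN_k\le\gamma_kN_{k+1}$. The monomials of $B_k$ of degree $n\geq N_k$ come from $b$ and are bounded by $e^{Cn}$. Hence
$$w_n(B_k)\le\exp(Cn+\gamma_kt_kN_{k+1})\qquad(n<N_{k+1}).$$
Apply Proposition \ref{prop:riesz} to $B_k$, with the index $k+1$ and $N=N_{k+1}$. Working modulo $x^{N_{k+1}}$, we get matrices
$$G=S_k[S_k^{-1}]_{k+1},\qquad H=[S_k]_{k+1}S_k^{-1}=S_{k+1}S_k^{-1}$$
such that $\|G\|$, $\|H\|$ and $\|B_k\|$ are at most $W=\exp\big((C+\gamma_kt_k)N_{k+1}\big)$.

The matrix $HG-I$ has only $(k+1)$-resonant monomials of positive degree. By Proposition \ref{prop:res}(3), $(HG-I)^s\equiv0$ modulo $x^{N_{k+1}}$. Therefore
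\begin{equation}\label{eq:Hinv}
\|H^{-1}\|=\|G(HG)^{-1}\|\le2^sW^{2s-1}.
\end{equation}
Since $B_{k+1}\equiv HB_k\sg(H)^{-1}$ modulo $x^{N_{k+1}}$, we find
$$t_{k+1}\le(2s+1)\gamma_k\,t_k+C .$$
The factor $(2s+1)\gamma_k$ is at most $6s^2$ if $k$ is periodic, and at most $3s^2/\kappa=1/(12s^2)$ otherwise. By Proposition \ref{prop:res}(4), $t_{k+2}\le t_k/2+C$. So $(t_k)$ is bounded.

It follows that $(B_k)$ is moderate and that $W\le e^{CN_{k+1}}$. By \eqref{eq:Hinv}, Lemma \ref{lem:glue} applies to $(S_k)$. It gives $F$ such that $G_k=FS_k^{-1}$ is a moderate unit. The truncations of $A_b=FA_0\sg(F)^{-1}$ are the matrices $G_kB_k\sg(G_k)^{-1}$, which are moderate. Hence $A_b$ converges.

Finally, a subalgebra containing the $\End(V_\la)$ is a sum of blocks. If it contains the coefficients of $b$, it contains those of every $S_k$, and hence those of $F$ and $A_b$.
\end{proof}

\section{Analytic classification of $q$-difference modules}

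\subsection{Generalities}\label{subsec:gen}

A \emph{$q$-difference module} over $\bK$, or over $\what\bK=\C((x))$, is a finite dimensional vector space $M$ with a bijective $\sg$-semilinear operator $\Sigma$. Morphisms are the linear maps commuting with $\Sigma$. The completion of a module over $\bK$ is $\what M=M\otimes_\bK\what\bK$. A \emph{lattice} is a free submodule of full rank over $\cO$, or over $\C[[x]]$. Completion gives a bijection between the lattices of $M$ and those of $\what M$.

Let $\alpha=d/n$ be in lowest terms, with $n\geq1$. A module is \emph{pure of slope $\alpha$} if some lattice $L$ satisfies $x^d\Sigma^nL=L$. Its \emph{exponents} are the classes modulo $q^\Z$ of the eigenvalues of $x^d\Sigma^n$ on $L/xL$. They do not depend on $L$, since any two lattices are commensurable. For $\alpha=0$ the module is \emph{fuchsian}. An invertible matrix $A$ defines the module $M_A$, in which $\Sigma v=A\sg(v)$.

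We use the formal classification in the following form; see \cite[Thm.~3.12 and 3.14]{SV}, \cite{Sau} and \cite[\S3.6]{DV}.
\begin{itemize}
\item[(F1)] Every module over $\what\bK$ is a direct sum of pure modules of distinct slopes. There is no non-zero morphism between pure modules of different slopes.
\item[(F2)] Every fuchsian module over $\what\bK$ is isomorphic to $\what M_{A_0}$ for a constant matrix $A_0$.
\end{itemize}

Let $\cB_q^f(\La)$ be the category of fuchsian modules over $\bK$ whose exponents are represented in $\La$. Any finite family of fuchsian modules lies in such a category. Let $M$ be one of its objects. After multiplying the generalized eigenspaces in (F2) by powers of $x$, we may assume that the spectrum of $A_0$ is contained in $\La$. Approximating the corresponding basis of $\what M$ by a basis of $M$ shows that $M\cong M_A$ for a system $A=A_0+O(x)$.

The normalized solution $F$ is an isomorphism $\what M_{A_0}\to\what M_A$. Let $A'_0\in GL(V')$ also have its spectrum in $\La$. A morphism $\sum f_nx^n:\what M_{A_0}\to\what M_{A'_0}$ satisfies $f_nA_0=q^nA_0'f_n$, so it is constant. Thus the formal morphisms $\what M_A\to\what M_{A'}$ are the matrices
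\begin{equation}\label{eq:morph}
F'fF^{-1},\qquad f\in\Hom(V,V'),\quad fA_0=A_0'f .
\end{equation}

\subsection{Main result}

Let $\cS(\La)$ be the following category. An object is a triple $(V,A_0,b)$, where $A_0\in GL(V)$ has its spectrum in $\La$ and $b\in\cR(V)$. A morphism $(V,A_0,b)\to(V',A_0',b')$ is a linear map $f$ such that $fA_0=A_0'f$ and the sequence $\big(S_k(b')fS_k(b)^{-1}\big)_k$ is moderate.

\begin{thm}\label{thm:main}
Let $|q|=1$, with $q$ not a root of unity.
\begin{enumerate}
\item Every module over $\bK$ is a direct sum of pure modules. For each $\alpha\in\Q$, the category of pure modules of slope $\alpha$ is equivalent to $\cB_q^f$. This equivalence preserves exponents and extends to an equivalence of the formal categories that commutes with completion.
\item The assignment $M_A\mapsto(V,A_0,b(A))$, $\varphi\mapsto\varphi(0)$, is an equivalence of categories $\cB_q^f(\La)\to\cS(\La)$.
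\end{enumerate}
\end{thm}

With (F1), the first part gives Theorem \ref{intro:graded}. With Theorem \ref{thm:param}, the second gives Theorem \ref{intro:main}.

\begin{proof}[Proof of part 2]
By Theorems \ref{thm:fact} and \ref{thm:param}(1), we have $F\equiv G_kS_k(b(A))$ for a moderate unit $(G_k)$, and likewise for $A'$. The truncations of the formal morphism \eqref{eq:morph} are therefore
$$G'_k\,\big(S_k(b(A'))\,f\,S_k(b(A))^{-1}\big)\,G_k^{-1}.$$
So this morphism converges if and only if $f$ is a morphism of $\cS(\La)$, and the functor is fully faithful.

Given $b$, let $F$ be the normalized solution of $A_b$. Both $FS_k(b)^{-1}$ and $FS_k(b(A_b))^{-1}$ are moderate units. Hence the identity of $V$ is an isomorphism between $(V,A_0,b)$ and $(V,A_0,b(A_b))$.
\end{proof}

\subsection{The slopes}

\begin{prop}\label{prop:slopes}
For every module $M$ over $\bK$, the pure summands of $\what M$ are defined over $\bK$.
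\end{prop}

\begin{proof}
Let $\what M'$ be the summand of largest slope $\alpha$, and let $n$ be a common denominator of all the slopes. Put $\Phi=x^{n\alpha}\Sigma^n$. There are lattices $L'$ in $\what M'$ and $L''$ in the sum of the other summands such that $\Phi L'=L'$ and $\Phi L''\subset xL''$. Choose a basis of $L'\oplus L''$ made of elements of $M$ and congruent modulo $x$ to a basis adapted to the sum. In this basis, $\Phi$ has a block matrix $(D_{ij})_{i,j=1,2}$ over $\cO$. The block $D_{11}(0)$ is invertible and the three other blocks vanish at $0$.

The subspace $\what M'$ is the graph of a formal matrix $Z=O(x)$. Its invariance under $\Phi$ reads
$$Z=(D_{21}+D_{22}\,\sg^nZ)(D_{11}+D_{12}\,\sg^nZ)^{-1}.$$
The right hand side is an $x$-adic contraction, so the formal solution is unique. It is also a contraction of the unit ball of bounded holomorphic matrices on a small disc, because $\sg$ is an isometry there. Hence $Z$ converges and $\what M'$ is defined over $\bK$.

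Passing to the quotient and using induction, we see that for every $\beta$ the sum of the summands of slope at least $\beta$ is defined over $\bK$. Now apply this to the $q^{-1}$-difference module $(M,\Sigma^{-1})$, whose slopes are the opposites of those of $M$. It shows the same for the summands of slope at most $\beta$. Intersecting the two subspaces gives the result.
\end{proof}

To change the slope we shall change the variable, by means of the next lemma.

\begin{lemma}\label{lem:var}
Let $L$ be a free $\cO$-module of finite rank. Let $T:L\to L$ be semilinear for a power of $\sg$, with $T^mL=x^pL$ for some $m,p\geq1$. For $f\in\C\{t\}$ and $v\in L$, the $x$-adic sum $f(T)v$ lies in $L$. This makes $L$ a free $\C\{T\}$-module of finite rank. The same holds for formal series.
\end{lemma}

\begin{proof}
Write $T^m=x^pU$, where $U$ is a semilinear bijection of $L$. Choose a basis and put $|v|_R=\sum|v_{(n)}|R^n$. As $|q|=1$, we have $|U^{\pm1}v|_R\le C|v|_R$ for all small $R$, with $C$ independent of $R$. So $|T^{mj}v|_R\le(CR^p)^j|v|_R$. Taking $R$ small shows that $\C\{T^m\}$ acts on $L$, and therefore so does $\C\{T\}$.

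Every $v$ is uniquely $v_0+T^mv'$, where $v_0$ is a polynomial vector of degree less than $p$. Moreover $|v_0|_R\le|v|_R$ and $|v'|_R\le CR^{-p}|v|_R$. Iterating gives a unique expansion $v=\sum_j T^{mj}v_j$, with $v_j$ of degree less than $p$ and of at most geometric growth. Thus $L$ is free of finite rank over $\C\{T^m\}$. Over $\C\{T\}$ it is finitely generated, and it is torsion free because $T$ is injective. Hence it is free. The formal case needs no estimates.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
The decomposition is Proposition \ref{prop:slopes}. Let $\alpha=d/n$ be in lowest terms and choose integers $a,h$ with $an-hd=1$. In the algebra $\cQ$ generated by $x^{\pm1}$ and $\Sigma^{\pm1}$, with the relation $\Sigma x=qx\Sigma$, set
$$X=x^a\Sigma^h,\qquad Y=x^d\Sigma^n .$$
Then $YX=qXY$. Up to powers of $q$, we have $x=X^nY^{-h}$ and $\Sigma=X^{-d}Y^a$. So $(X,Y)$ gives a second presentation of $\cQ$ of the same form.

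Let $M$ be pure of slope $\alpha$, with a lattice $L_1$ such that $YL_1=L_1$. The lattice $L=\sum_{0\le i<n}X^iL_1$ satisfies $YL=L$, $X^nL=xL$ and $XL\subset L$. By Lemma \ref{lem:var}, $M$ is a finite dimensional vector space over $\C(\{X\})$, with lattice $L$. The $x$-adic and $X$-adic topologies agree, and $Yf(X)=f(qX)Y$ by continuity. So $(M,Y)$ is a fuchsian $q$-difference module over $\C(\{X\})$. The exponents are unchanged, because the eigenvalues of $Y$ on $L/xL=L/X^nL$ are those on $L/XL$ multiplied by powers of $q$.

Conversely, a fuchsian module over $\C(\{X\})$ is a $\cQ$-module. If $L$ is a lattice with $YL=L$, then $x$ is semilinear over $\C\{X\}$ and $xL=X^nL$. Lemma \ref{lem:var}, with the variables exchanged, makes it a $q$-difference module over $\bK$, pure of slope $\alpha$.

Neither construction changes the underlying topological $\cQ$-module, which determines all the other structure. On both sides the morphisms are the continuous $\cQ$-linear maps. The two constructions are therefore mutually inverse. They work equally for formal modules and commute with completion.
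\end{proof}

\section{Structure of $\cB_q$. Comparison with \cite{DV} and \cite{RSZ}}

We now prove Theorem \ref{intro:cons}. The existence of an arrow $\la\to\mu$ depends only on the classes of $\la$ and $\mu$ modulo $q^\Z$. From now on, $\La$ is exactly the spectrum of $A_0$.

\begin{lemma}\label{lem:arrows}
For $c$ large enough, every $k$-resonant type $(\la,\mu,n)$ with $n>0$ satisfies $\la\to\mu$.
\end{lemma}

\begin{proof}
There is $c_1>0$ such that $|q^n\mu/\la-1|\geq e^{-c_1n}$ for all $n\geq1$ and all pairs in $\La$ without an arrow $\la\to\mu$. If such a pair had a $k$-resonant type of positive degree, Lemma \ref{lem:scales}(3) would give $e^{-c_1\kappa N_k}\le(\Gamma+2)e^{-cN_k}$. For large $c$ this fails for every $k$.
\end{proof}

We take $c$ that large in what follows.

\subsection{Submodules and rigid modules}

Let $\cP$ be the algebra generated by the $\End(V_\la)$ and by the blocks $\Hom(V_\la,V_\mu)$ with $\la\to\mu$.

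\begin{prop}\label{prop:P}
Every system is equivalent, by a convergent matrix $I+O(x)$, to a system with coefficients in $\cP$. If there is no arrow, it is equivalent to $A_0$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:arrows}, $b=b(A)$ has coefficients in $\cP$. So does $A_b$, by Theorem \ref{thm:param}(2). The proof of Theorem \ref{thm:main}(2) shows that $f=I$ gives an isomorphism $M_A\to M_{A_b}$. If there is no arrow, then $b=0$ and $[F]_k=I$, so $F$ converges by Theorem \ref{thm:fact}.
\end{proof}

For instance, if the eigenvalues of $A_0$ are simple and no two distinct ones are joined by an arrow, the system is analytically diagonalizable. This holds even for super-Liouville $q$.

The converse statements come from lacunary series, in the spirit of the rank two example of \cite[\S3.3]{DV}. Let $\Xi$ be the space of sequences $\xi=(\xi_i)_{i\geq1}$ of elements $\xi_i=(\xi_{i,l})_{l\geq0}$ of $\{0,1\}^{\mathbb N}$. The relation $E_1$ identifies $\xi$ and $\xi'$ when $\xi_i=\xi'_i$ for all large $i$.

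\begin{prop}\label{prop:E1}
Suppose that $\la\to\mu$. There are systems $A_\xi$, $\xi\in\Xi$, whose coefficients depend continuously on $\xi$, such that $M_{A_\xi}\cong M_{A_{\xi'}}$ if and only if $\xi\,E_1\,\xi'$.
\end{prop}

\begin{proof}
Choose $0<n_1<n_2<\cdots$ with $|q^{n_j}\mu/\la-1|\le e^{-jn_j}$. Put $m(i,l)=n_{2^i(2l+1)}$ and
$$g_\xi=\sum_{j\text{ odd}}e^{jn_j}x^{n_j}+\sum_{i,l}\xi_{i,l}\,e^{i\,m(i,l)}x^{m(i,l)} .$$
The series $(\la-\mu\sg)g_\xi$ has bounded coefficients. For $a\in\C$, the series $g_{\xi'}-ag_\xi$ converges if and only if $a=1$ and $\xi\,E_1\,\xi'$.

If $\la=\mu$, take $F_\xi=e^{g_\xi}I$ and $A_\xi=e^{g_\xi-\sg g_\xi}A_0$. The morphisms \eqref{eq:morph} are the matrices $e^{g_{\xi'}-g_\xi}f$, and the claim follows.

If $\la\neq\mu$, choose a non-zero $E\in\Hom(V_\la,V_\mu)$ with $A_0E=\mu E$ and $EA_0=\la E$. Take $F_\xi=I+g_\xi E$ and $A_\xi=A_0+(\la g_\xi-\mu\sg g_\xi)E$. The morphisms \eqref{eq:morph} are the matrices $f+g_{\xi'}Ef-g_\xi fE$. If one of them converges with $f$ invertible, apply a linear form equal to $1$ on $Ef$. Then some $g_{\xi'}-ag_\xi$ converges, so $\xi\,E_1\,\xi'$. For the converse take $f=I$.
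\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:cons}(1), (2) and (4)]
Theorem \ref{thm:main}(1) reduces assertion 1 to the fuchsian case. There it follows from Propositions \ref{prop:P} and \ref{prop:E1}, since $E_1$ has continuum many classes.

In assertion 2, the formal summand is $F\big(V'\otimes\what\bK\big)$, where $V'=\bigoplus_{\la\in\La'}V_\la$. If no arrow leaves $\La'$, then $\cP$ stabilizes $V'$, and the summand converges by Proposition \ref{prop:P}. If an arrow $\la\to\mu$ leaves $\La'$, the summand for $A_\xi$ is the graph of $g_\xi E$, which diverges.

For assertion 4, give the set of systems the Borel structure defined by the Taylor coefficients. Proposition \ref{prop:E1} is a Borel reduction of $E_1$ to analytic isomorphism. A.~Kechris and A.~Louveau \cite{KL} proved that $E_1$ is not Borel reducible to the orbit relation of any Borel action of a Polish group on a standard Borel space.
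\end{proof}

\subsection{Simple objects}

\begin{proof}[Proof of Theorem \ref{intro:cons}(3)]
Suppose that the condition on paths fails. If $s\geq2$, there is a proper non-empty subset of $\La$ that no arrow leaves, and assertion 2 provides a proper submodule. If $s=1$, there is no arrow, so the module is $M_{A_0}$, which is not simple.

Suppose that the condition holds. Keep the arrows between distinct exponents if $s\geq2$, and the loop if $s=1$. Let $\cE$ be the union of bases of the corresponding blocks. It generates the algebra $\End(V)$. Let $(E_j)_{j\geq1}$ be a sequence in $\cE$ that takes each value infinitely often.

We take $b=\sum_jE_jx^{n_j}$, where the type of $E_jx^{n_j}$ has divisor at most $e^{-(j+c)n_j}$. If $N_{k_j}\le n_j<N_{k_j+1}$, this type is $k_j$-resonant, so $b\in\cR(V)$. Let $Z_j$ solve $Z_jA_0-q^{n_j}A_0Z_j=E_j$. We claim that the $n_j$ can be chosen successively, with $k_j$ increasing, so that
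\begin{equation}\label{eq:sparse}
S_{k_j}(b)=I+Z_jx^{n_j}+O(x^{n_j+1}).
\end{equation}
It suffices to check that, if \eqref{eq:sparse} holds and no further term is added to $b$, then $S_k=I$ for all large $k$. If $s\geq2$, the block containing $E_j$ and $Z_j$ has square zero. So $S_k=I+Z_jx^{n_j}$ as long as this monomial is $k$-resonant, and $S_k=I$ afterwards; the latter case occurs because $\rho_k\to0$. If $s=1$, the index $k_j$ is periodic, so $k_j+1$ is not. Then $U_{k_j+1}=\{I\}$ by Proposition \ref{prop:res}(3), and $S_k=I$ for $k>k_j$. This proves the claim.

Assume that $M_{A_b}$ has a proper non-zero submodule. It belongs to $\cB_q^f(\La)$, so by Theorem \ref{thm:main} it gives an injective morphism $\iota$ from an object $(W,A_0|_W,b')$, where $0\neq W\neq V$. Let $\pi:V\to V/W$ be the projection. By \eqref{eq:sparse}, the coefficient of $x^{n_j}$ in $\pi S_{k_j}(b)\,\iota\,S_{k_j}(b')^{-1}$ is $\pi Z_j\iota$. Moderation gives $|\pi Z_j\iota|\le e^{Cn_j}$.

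On the other hand, some $E\in\cE$, in a block $\Hom(V_\la,V_\mu)$, has $\pi E\iota\neq0$. Let $Z(z)\in\Hom(W_\la,(V/W)_\mu)$ solve $ZA_0-zA_0Z=\pi E\iota$. This is a non-zero rational function of $z$ that vanishes at infinity. Its only possible pole is $\la/\mu$, so it has a pole there. When $E_j=E$ and $j$ is large, we get $|\pi Z_j\iota|=|Z(q^{n_j})|\geq C^{-1}e^{jn_j}$, a contradiction.
\end{proof}

\begin{rmk}
The points $\la$ of the unit circle with $1\to\la$ and $\la\to1$ form a dense $G_\delta$ set, because $\{q^n:n\geq j\}$ is dense for every $j$. Taking $\La=\{1,\la\}$ with $\la\notin q^\Z$ shows that, for every $q$, there are simple fuchsian modules of every rank. In contrast, simple fuchsian modules have rank one in the admissible case \cite[\S3.4]{DV}.
\end{rmk}

\subsection{The case where $q$ is not super-Liouville}

Suppose that $|q^n-1|\geq e^{-c_1n}$ for all $n\geq1$. For $c$ large we have $N_k=\kappa^k$ and $|q^m-1|>10\rho_k$ for $0<m<2N_{k+1}$.

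\begin{rmk}
Consider the series $\sum_n x^n/\prod_{l=1}^n(1-q^l\theta)$, where $\theta\notin q^{\Z_{<0}}$. For any $q$, its convergence forces $|1-q^n\theta|\geq e^{-Cn}$, because the other factors are bounded above. The converse holds when $N_k=\kappa^k$, by Proposition \ref{prop:product}. Hence the hypothesis of Theorem \ref{intro:DV} says that $q$ is not super-Liouville. Under that hypothesis, an integral slope is admissible in the sense of \cite{DV} exactly when its exponents carry no arrow. Theorem \ref{intro:cons}(1) extends this criterion to every $q$. For super-Liouville $q$, it says that only the zero module is determined by its completion.
\end{rmk}

If two distinct types $(\la,\mu,n)$ and $(\la,\mu,n')$ were $k$-resonant, we would have $|q^{n-n'}-1|\le4\rho_k$. If $(\la,\mu,n)$ and $(\mu,\la,n')$ were, we would have $|q^{n+n'}-1|\le3\rho_k$. So each unordered pair of distinct exponents carries at most one $k$-resonant type of positive degree, and no type $(\la,\la,n)$ with $n>0$ is $k$-resonant. The invariant $[F]_k$ therefore lies in a unipotent group of dimension
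$$\dim U_k\le\sum_{\{\la,\mu\}\subset\La,\ \la\neq\mu}\dim V_\la\cdot\dim V_\mu .$$
For $|q|\neq1$, the analytic moduli come from pairs of distinct slopes and are finite in number \cite{RSZ}. Here they come from pairs of exponents of the same slope, and there are finitely many at each scale.

\begin{exa}
Let $A_0=\diag(\la,\mu)$ with $\la/\mu\notin q^\Z$, and write $b=uE_{21}+vE_{12}$, where $E_{21}$ and $E_{12}$ are the elementary matrices. At each scale, $S_k(b)$ is one of
$$I,\qquad I+\frac{u_{(n)}}{\la-q^n\mu}E_{21}x^n,\qquad I+\frac{v_{(n)}}{\mu-q^n\la}E_{12}x^n .$$
So $\diag(1,a)$ is an isomorphism from $b$ to $b'$ if and only if $u'-au\in(\la-\mu\sg)\cO$ and $v'-a^{-1}v\in(\mu-\la\sg)\cO$. A type of degree $n\in[N_k,N_{k+1})$ that is not $k$-resonant has divisor at least $e^{-cn}$. Hence every class modulo these two subspaces is represented by a parameter $b$. The set of analytic classes in the formal class of $A_0$ is therefore
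$$\Big(\cO/(\la-\mu\sg)\cO\ \oplus\ \cO/(\mu-\la\sg)\cO\Big)\Big/\C^* ,$$
where $\C^*$ acts with weights $1$ and $-1$.
\end{exa}

\end{document}
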